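\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,textheight=22cm,textwidth=15cm,centering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator*{\colim}{colim}
\def\id{\mathrm{id}}\def\op{\mathrm{op}}\def\Br{\mathrm{Br}}\def\Sp{\mathrm{Sp}}
\def\St{\mathbb{S}\mathrm{t}}\def\Sch{\mathsf{Sch}}
\def\ind{\mathsf{ind}}\def\res{\mathsf{res}}
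\def\bA{\mathbb{A}}\def\bD{\mathbb{D}}\def\hD{\widehat{\mathbb{D}}}
\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}\def\cU{\mathcal{U}}\def\one{\mathbf{1}}
\newcommand{\an}[1]{\langle #1\rangle}

\begin{document}
\begin{abstract}
We introduce perverse schobers for an arbitrary Coxeter group $W$. The definition rests on a Bruhat filtration, which we construct for every cube of adjunctions of stable $\infty$-categories. We prove that every $W$-schober has a homotopy coherent braid monodromy and that, for finite $W$, every coherent action of the braid group on a presentable stable $\infty$-category arises in this way. For symmetric groups we recover the $\mathbb A_n$-schobers of Dyckerhoff and Wedrich, and thereby prove their conjecture that these carry coherent braid group actions. Finally, we construct the \emph{walking $W$-schober} and compute the Grothendieck groups of its mapping categories.
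\end{abstract}
\title{Coxeter Schobers and Coherent Braid Group Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $(W,S)$ be a Coxeter system. Consider stable $\infty$-categories $X_I$, one for each $I\subset S$ that generates a finite subgroup $W_I$, together with a coherent system of exact functors $\Res^K_J\colon X_K\to X_J$ for $J\subset K$, each having a left adjoint $\Ind_J^K$. We call this a \emph{$W$-cube}. Every $s\in S$ determines a twist
\[
T_s=\cof\big(\id\to\Res^{s}_\emptyset\Ind^{s}_\emptyset\big)\colon X_\emptyset\to X_\emptyset .
\]

In rank one a cube is a single adjunction. Those with invertible twist and cotwist are the spherical adjunctions of \cite{AL}, which model perverse schobers on a disk \cite{KS14}. Abell\'an and G\"odicke \cite{AG} constructed the locally stable $(\infty,2)$-category that classifies them, and proposed to look for such descriptions over other stratified spaces.

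A central case in higher dimension is the quotient $W\backslash\mathfrak h$ of a Cartan subalgebra. Kapranov and Schechtman suggested in \cite[\S4]{KS14} that the braid group actions attached to flag varieties extend to schobers on this space, a notion that remained to be defined. Dyckerhoff and Wedrich \cite{DW} gave a definition for symmetric groups. They derived the braid relations up to homotopy, obtained a coherent action for three strands, and conjectured that a coherent action always exists (see \cite[\S1.4]{DW}). The aim of this paper is to define schobers for every Coxeter group and to prove this conjecture in that generality.

Our starting point is that \emph{every} $W$-cube has a Bruhat filtration. To each double coset $W_JdW_I$, with $d$ of minimal length, we attach a functor $\an{\delta_{JdI}}\colon X_I\to X_J$. For $I,J\subset K$, those with $d\in W_K$ are the graded pieces of a canonical filtration of $\Res^K_J\Ind^K_I$. When $dId^{-1}=J$ we write $T_d$ for this functor and call it a \emph{twist}. In general we put $J'=J\cap dId^{-1}$ and $I'=d^{-1}J'd$, and obtain a natural map
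\begin{equation}\label{eq:lambda}
\lambda_{JdI}\colon \Ind_{J'}^J\,T_d\,\Res^I_{I'}\longrightarrow\an{\delta_{JdI}} .
\end{equation}
A cube is a \emph{$W$-schober} if all twists and all maps \eqref{eq:lambda} are invertible. Thus a schober satisfies a categorified Langlands formula for the constant term of an Eisenstein series. Only finitely many of these conditions need to be checked (see Theorem~\ref{thm:criterion} and Proposition~\ref{prop:perv}).

\begin{introthm}\label{A}
A $W$-cube is a $W$-schober if and only if the following holds for all $s,t\in K\subset S$ with $W_K$ finite. Let $I=K\setminus s$ and $J=K\setminus t$, and let $W_JdW_I$ contain the longest element $w_K$. If $t=w_Ksw_K$, then $T_d$ is an equivalence. Otherwise, $\lambda_{JdI}$ is an equivalence.

If $W$ is a Weyl group, the Grothendieck groups of a $W$-schober define a perverse sheaf on $W\backslash\mathfrak h$.
\end{introthm}

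The constructible derived categories of the partial flag varieties of a reductive group form a $W$-schober (Proposition~\ref{prop:flags}), as predicted in \cite{KS14}. Our main result determines the monodromy of schobers. It combines Corollary~\ref{cor:action} and Theorem~\ref{thm:realize}.

\begin{introthm}\label{B}
Every $W$-schober $X$ determines a local system of stable $\infty$-categories on the orbit space of the complexified hyperplane complement of $W$, with fibre $X_\emptyset$ and monodromies $T_s$. For finite $W$ this is a homotopy coherent action of the braid group $\Br_W$. Conversely, for finite $W$, every coherent action of $\Br_W$ on a presentable stable $\infty$-category is the monodromy of a $W$-schober.
\end{introthm}

We construct the monodromy for all the categories $X_I$ at once (Theorem~\ref{thm:mon}). In type $A$ we then prove the following (see Theorem~\ref{thm:DW}).

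\begin{introthm}\label{C}
Passing to opposite categories identifies the $\mathbb A_n$-schobers of \cite{DW} with $S_{n+1}$-schobers. Hence the Dyckerhoff--Wedrich conjecture holds: the twists of any $\mathbb A_n$-schober extend to a coherent action of $\Br_{n+1}$. More generally, its higher twists extend to a local system on every stratum of $\operatorname{Sym}^{n+1}(\mathbb C)$.
\end{introthm}

This applies to the examples of \cite{DW,vdK}: configurations of spherical objects, singular Soergel bimodules with their Rickard complexes, and nilHecke algebras.

Our last result (Theorem~\ref{thm:walking}) shows that the axioms force no unexpected relations. Let $\Pi$ be the ribbon groupoid of $W$, defined in Section~\ref{sec:braid}. It has $\Pi(\emptyset,\emptyset)=\Br_W$.

\begin{introthm}\label{D}
There is a locally stable $(\infty,2)$-category $\Sch_W$ that classifies $W$-schobers. The group $K_0(\Sch_W(I,J))$ is free on the classes of
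\[
\Ind_{J'}^J\,T_\beta\,\Res^I_{I'},\qquad I'\subset I,\quad J'\subset J,\quad \beta\in\Pi(I',J').
\]
In particular, $K_0(\Sch_W(\emptyset,\emptyset))\cong\mathbb Z[\Br_W]$.
\end{introthm}

\subsection*{Relation to the literature and future directions}
The closest earlier work is \cite{DW}. Its categorified bialgebra relation is the type $A$ precursor of our Langlands filtration. The role of the Langlands formula for perverse sheaves on $W\backslash\mathfrak h$ is explained in \cite{KS22,KSSY}. Okitani \cite{Ok} defines schobers along plane curves by other means, and compares them with $\mathbb A_2$-schobers.

We borrow several ideas. Building a categorical object one Schubert cell at a time is the method of Tao and Travkin \cite{TT20} for Hecke categories. Our indexing $2$-category is the singular Coxeter monoid of Elias and Ko \cite{EK} with its Bruhat order. The passage from length-additive products to braid groups is due to Deligne \cite{De} and Dobrinskaya \cite{Do}. The converse in Theorem~\ref{B} extends Segal's theorem \cite{Se} that autoequivalences are twists, and our nil-Coxeter construction generalizes the square-zero extension that appears in rank one.

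As in \cite{DW}, cotwists are not required to be invertible. In rank one, the walking spherical adjunction of \cite{AG} is therefore a further localization of $\Sch_W$. We do not describe the mapping categories of $\Sch_W$ beyond their Grothendieck groups, and our definition uses a choice of Coxeter generators. A full description of these categories and a coordinate-free definition remain open.

\subsection*{Notation and background}
From now on, ``category'' means $\infty$-category and ``$2$-category'' means $(\infty,2)$-category. We write $\St$ for the $2$-category of stable categories. A $2$-category is \emph{locally stable} if it is enriched in stable categories.

\medskip\noindent\textbf{Coxeter groups.} See \cite[\S2.3]{AB} and \cite[Ch.~2]{BB} for the facts below.
\begin{itemize}
\item The set $S$ is finite. We write $e$ for the unit, $\ell$ for the length, $\le$ for the Bruhat order, $*$ for the Demazure product, and $L(w),R(w)$ for the descent sets. A \emph{lower set} is a subset of $W$ that is downward closed for $\le$.
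\item A subset $I\subset S$ is \emph{spherical} if $W_I$ is finite, with longest element $w_I$. Descent sets are spherical. Spherical subsets form a poset $\cP$, and $I,J,K,D$ always denote its elements.
\item The symbol $[JdI]$ denotes the double coset $W_JdW_I$, with $(J,I)$ remembered and with $d$ \emph{its minimal element}. We put $J'=J\cap dId^{-1}$ and $I'=d^{-1}J'd$. An element $w$ is maximal in $W_JwW_I$ exactly when $J\subset L(w)$ and $I\subset R(w)$.
\item Double cosets are ordered by comparing minimal elements, or equivalently maximal ones. These choices give the left and right adjoints of the monotone map $W\to W_J\backslash W/W_I$.
\item A \emph{ribbon} $d\colon I\to J$ is an element with $dId^{-1}=J$ that is minimal in $dW_I=W_Jd$. Ribbons compose. For any $[JdI]$, the element $d$ is a ribbon $I'\to J'$. The ribbons $w_Jw_D$, for $J\subset D$ with $|D\setminus J|=1$, are called \emph{elementary}.
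\end{itemize}
We will often use the next lemma and its mirror image under $w\mapsto w^{-1}$. Part (1) is the theorem of Kilmoyer and Howlett. Part (2) follows from (1) and the subword property.

\begin{lem}\label{lem:K}
Let $[KdI]$ be a double coset and $K'=K\cap dId^{-1}$.
\begin{enumerate}
\item We have $W_K\cap dW_Id^{-1}=W_{K'}$. Each element of $[KdI]$ is uniquely a product $udv$ with $v\in W_I$ and $u\in W_K$ minimal in $uW_{K'}$, and lengths add.
\item For $J\subset K$, the map $[JuK']\mapsto[J,ud,I]$ is an isomorphism from the poset of $(J,K')$-cosets in $W_K$ to the poset of $(J,I)$-cosets in $[KdI]$. Moreover, $J\cap uK'u^{-1}=J\cap (ud)I(ud)^{-1}$.
\end{enumerate}
\end{lem}

\section{The Bruhat filtration}\label{sec:bruhat}
In this section we extend an arbitrary cube to a lax functor on a $2$-category of presheaves on double cosets.

\begin{const}
Let $\bD$ be the strict $2$-category whose objects are the spherical subsets, with mapping posets
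\[
\bD(I,J)=\{w\in W: J\subset L(w),\ I\subset R(w)\}\cong W_J\backslash W/W_I .
\]
Composition is the Demazure product, and $\id_I=w_I$. For $J\subset K$, the element $w_K$ defines $1$-morphisms $\ind\colon J\to K$ and $\res\colon K\to J$ with $\ind\dashv\res$. The latter form a functor $\cP^\op\to\bD$.

Passing to the free pointed category with finite colimits is a symmetric monoidal left adjoint. Applying it to mapping categories \cite{GH} gives a $2$-category $\hD$, and every functor $\bD\to\St$ extends to a locally right exact functor on $\hD$. Concretely, $\hD(I,J)$ consists of the presheaves of pointed spaces on $\bD(I,J)$ that are finitely built from the representables $h_w$.

Suppose that $Y\subset W$ is a difference of two finite lower sets, each stable under $W_J\times W_I$. We write $\one_Y\in\hD(I,J)$ for the presheaf with value $S^0$ on $Y$ and a point elsewhere. For a single double coset we obtain the \emph{skyscraper}
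\[
\delta_{JdI}=\one_{[JdI]}\simeq\cof\Big(\colim_{v<w}h_v\to h_w\Big),\qquad w=\max\,[JdI].
\]
Each $\one_Y$ is an iterated extension of skyscrapers. The automorphism space of a skyscraper is contractible, so identifications between skyscrapers are unique. For a ribbon $d\colon I\to J$ we abbreviate $\delta_{JdI}$ to $\delta_d$.
\end{const}

\begin{lem}\label{lem:rules}
The following hold in $\hD$.
\begin{enumerate}
\item $\res\circ\one_Y\simeq\one_Y$ and $\one_Y\circ\ind\simeq\one_Y$.
\item If $J\subset K$ and $d$ is minimal in $W_KdW_I$, then $\ind\circ\delta_{JdI}\simeq\delta_{KdI}$. The mirror statement holds for $-\circ\res$.
\item Suppose that $[KdI]=dW_I$, that $\ell(ud)=\ell(u)+\ell(d)$, and that $ud$ is minimal in $W_JudW_I$. Then $\delta_{JuK}\circ\delta_{KdI}\simeq\delta_{J,ud,I}$.
\end{enumerate}
\end{lem}
\begin{proof}
In $\bD$, composition with $\ind$ is the projection $\pi\colon\bD(I,J)\to\bD(I,K)$, and composition with $\res$ is its right adjoint. The map $\pi$ also has a left adjoint $\sigma\colon[KdI]\mapsto[JdI]$. Evaluating on representables shows that $\res\circ-\simeq\pi^*$ and $\ind\circ-\simeq\sigma^*$ on presheaves. Together with the mirror argument, this gives (1) and (2).

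For (3), assume first that $I=J=K=\emptyset$. The object $\delta_s$ is the cofiber of the unit $\id\to\res\circ\ind$. So if $sd>d$, then $\delta_s\circ\delta_d$ is the cofiber of the nonzero map $\delta_d\to\one_{\{d,sd\}}$, which is $\delta_{sd}$. Induction on $\ell(u)$ settles this case. In general, (1) and (2) give $\res\circ\delta_{KdI}\simeq\delta_{\emptyset dI}\simeq\delta_{\emptyset d\emptyset}\circ\res$. Hence
\[
\delta_{JuK}\circ\delta_{KdI}\simeq\ind\circ\delta_{\emptyset u\emptyset}\circ\res\circ\delta_{KdI}\simeq\ind\circ\delta_{\emptyset,ud,\emptyset}\circ\res\simeq\delta_{J,ud,I}.\qedhere
\]
\end{proof}

\begin{defn}
A \emph{$W$-cube} is a functor $X\colon\cP^\op\to\St$ whose transition functors $\Res^K_J$ have left adjoints $\Ind_J^K$. A \emph{morphism of cubes} is a natural transformation whose mates with respect to these adjunctions are invertible.
\end{defn}

\begin{const}
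Fix a cube $X$. Let $\cM_I$ be the stable category of natural transformations from $J\mapsto\bD(I,J)$ to $J\mapsto X_J$, both viewed as functors on $\cP^\op$. Equivalently, consider the poset
\[
\Omega_I=\{(J,w):w\in\bD(I,J)\},\qquad (J,v)\le(K,w)\iff J\subset K\text{ and }v\le w .
\]
Then $\cM_I$ consists of the sections $m$ over $\Omega_I$ of the bicartesian fibration classified by $X$ that carry each edge $(J,w)\to(K,w)$ to a cartesian edge. Thus $m(J,w)\simeq\Res^K_Jm(K,w)$. We put $\ev m=m(I,w_I)\in X_I$.

An element $u\in\bD(I,J)$ acts by $(um)(K,v)=m(K,v*u)$. This makes $\cM$ a functor $\bD\to\St$, which we extend to $\hD$. For $a\in\hD(I,J)$ and $m\in\cM_I$ we write
\[
am\in\cM_J,\qquad m(a)=\ev(am)\in X_J .
\]
Then $m(h_w)=m(J,w)$ and $m(\res\circ a)\simeq\Res m(a)$. The unit of $\ind\dashv\res$ therefore induces maps
\begin{equation}\label{eq:mu}
\mu_a\colon\Ind_J^K m(a)\to m(\ind\circ a),
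\end{equation}
which are natural in $a$ and $m$ and compatible with composition of inductions.
\end{const}

\begin{defn}
Let $w\in\bD(I,\emptyset)$ and $D=L(w)$. Put $\Lambda_w=\{(J,v)\in\Omega_I: J\subset D,\ v<w\}$ and
\[
\partial_wm=\cof\Big(\colim_{(J,v)\in\Lambda_w}\Ind_J^Dm(J,v)\to m(D,w)\Big)\in X_D .
\]
We call $m\in\cM_I$ \emph{free on} a lower set $Z$ if $\partial_wm\simeq0$ for all $w\in Z\cap\bD(I,\emptyset)$ other than $w_I$. We call it \emph{free} if this holds for $Z=W$.
\end{defn}

\begin{prop}\label{prop:free}
The functor $\ev\colon\cM_I\to X_I$ has a fully faithful left adjoint $\Phi$, whose image consists of the free objects. If $m$ is free on $Z$, the counit $\Phi\ev m\to m$ is an equivalence on $Z$. Furthermore, $\ind\,\Phi x\simeq\Phi\Ind x$, and $\mu_{\id}$ is invertible for free $m$.
\end{prop}
\begin{proof}
Let $Z$ be a finite lower set of $\bD(I,\emptyset)$, let $w\in Z$ be maximal, and put $D=L(w)$. Consider a section over $Z$ that satisfies the cartesian condition over $Z\setminus w$. It satisfies the condition at $w$ exactly when its values at the $(J,w)$ are relative right Kan extended from $(D,w)$. The remaining elements below $(D,w)$ form $\Lambda_w$. By \cite[4.3.2.15]{HTT}, extending $m$ from $Z\setminus w$ to $Z$ thus amounts to choosing an object of $X_D$ under $\colim_{\Lambda_w}\Ind m$. In particular, we have a fibre sequence of mapping spectra
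\[
\hom(\partial_wm,n(D,w))\to\hom_Z(m,n)\to\hom_{Z\setminus w}(m,n).
\]
Induction starting from $w_I$ shows that each $x\in X_I$ extends to a free object, and that $\hom(m,n)\simeq\hom(\ev m,\ev n)$ for free $m$. The same induction proves the claim about the counit. The last two claims follow by passing to left adjoints in $\ev\circ\res\simeq\Res\circ\ev$.
\end{proof}

\begin{const}\label{const:lax}
For $a\in\hD(I,J)$ define $\an a\colon X_I\to X_J$ by $\an a x=(\Phi x)(a)$. This is right exact in $a$. The counit $\Phi\ev\to\id$ gives natural and associative comparison maps
\[
c_{b,a}\colon\an b\an a\to\an{b\circ a}.
\]
We have $\an\res\simeq\Res$ and $\an\ind\simeq\Ind$, and $c_{\ind,a}$ is the map \eqref{eq:mu} for $m=\Phi x$. The map $c_{b,a}$ is invertible if $b=\res$ or $a=\ind$. It is also invertible if $b$ is a skyscraper in a lower set on which all the objects $a\Phi x$ are free.

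For $I,J\subset K$ we get $\Res^K_J\Ind^K_I\simeq\an{h_{w_K}}$. This functor is therefore filtered, with graded pieces $\an{\delta_{JdI}}$ for $[JdI]\subset W_K$. We call this the \emph{Bruhat filtration}. For a ribbon $d$ we define the \emph{twist} $T_d=\an{\delta_d}$. The map $\lambda_{JdI}$ of \eqref{eq:lambda} is the comparison map of $\ind\circ\delta_d\circ\res\simeq\delta_{JdI}$.

Morphisms of cubes commute with the functors $\partial_w$. Hence they commute with $\Phi$ and with everything just constructed.
\end{const}

\section{Coxeter schobers}\label{sec:schobers}

\begin{defn}
A $W$-cube is a \emph{Mackey cube} if all the maps $\lambda_{JdI}$ are invertible. It is a \emph{$W$-schober} if, in addition, all twists $T_d$ are equivalences.
\end{defn}

We study these conditions through a one-sided version, which makes sense for any object of $\cM_I$.

\subsection{Mackey objects}
\begin{defn}
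An object $m\in\cM_I$ is \emph{Mackey at} $[JdI]$ if the map
\[
\mu\colon\Ind_{J'}^Jm(\delta_{J'dI})\to m(\delta_{JdI})
\]
is an equivalence. It is \emph{Mackey on} a lower set $Z$ if it is Mackey at every $[JdI]\subset Z$.
\end{defn}

For a double coset $C=[KdI]$ we define the \emph{translate} $m^C=\delta_{K'dI}\,m\in\cM_{K'}$. By Lemmas~\ref{lem:K} and~\ref{lem:rules}(3), for every $[JuK']\subset W_K$,
\begin{equation}\label{eq:translate}
m^C\text{ is Mackey at }[JuK']\iff m\text{ is Mackey at }[J,ud,I].
\end{equation}
The cosets containing $w_K$ correspond to those containing $\max C$.

\begin{lem}\label{lem:translate}
Let $w\in\bD(I,\emptyset)$, $D=L(w)$ and $C=W_DwW_I=[DdI]$. Then $\partial_wm\simeq\partial_{w_D}m^C$ for all $m\in\cM_I$.
\end{lem}
\begin{proof}
We work over the poset of those $(J,v)\in\Omega_I$ with $J\subset D$ and $v\le w$. The set $Z=\{v\le w\}\setminus C$ is a lower set stable under $W_D\times W_I$. Let $m^\flat\to m$ be the relative left Kan extension of the restriction of $m$ to $Z$, and let $\bar m$ be its cofiber. By transitivity of Kan extensions $\partial_wm^\flat\simeq0$, so $\partial_wm\simeq\partial_w\bar m$.

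Put $v_0=dw_I\in\bD(I,D')$. By Lemma~\ref{lem:K}, the map $\theta(J,u)=(J,u*v_0)$ identifies the part of $\Omega_{D'}$ over $W_D$ with the part of our poset over $C$. Since $\bar m$ vanishes on the lower set $Z$, the colimit defining $\partial_w\bar m$ can be computed over $C$. Thus $\partial_w\bar m\simeq\partial_{w_D}\theta^*\bar m$, and it remains to identify $\theta^*\bar m$ with $m^C$.

By definition,
\[
m^C(J,u)=\cof\Big(\colim_{v<v_0}m(J,u*v)\to m(J,u*v_0)\Big),
\]
where $v$ runs over $\bD(I,D')$. The elements $u*v$ in this colimit lie in $Z$, where $m$ and $m^\flat$ agree. It therefore suffices to show that the same formula gives zero for $m^\flat$.

In the colimit defining $m^\flat(J,v)$, the terms with first coordinate $J$ are cofinal, because $(J_1,v_1)\mapsto(J,w_J*v_1)$ is left adjoint to their inclusion. So $m^\flat(J,-)$ is left Kan extended from $Z$, and its right exact extension kills all skyscrapers in $C$. By Lemma~\ref{lem:rules}(3), $h_u\circ\delta_{D'dI}$ is an iterated extension of such skyscrapers.
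\end{proof}

\begin{prop}\label{prop:key}
Let $w\in\bD(I,\emptyset)$ with $w\ne w_I$, and let $m\in\cM_I$ be Mackey on $\{v<w\}$. Then $\partial_wm\simeq0$ if and only if $m$ is Mackey at $C=W_{L(w)}wW_I$.
\end{prop}
\begin{proof}
We induct on $\ell(w)$, for all $I$ and $m$ at once. Write $C=[DdI]$ with $D=L(w)$. We have $D'\neq D$. Otherwise $w=dw_I$, so that $L(d)\subset D$, and minimality of $d$ forces $d=e$ and $w=w_I$.

By \eqref{eq:translate}, $m^C$ is Mackey on $W_D\setminus w_D$. Since $\ell(w_D)\le\ell(w)$, it is free on this set by induction. Hence the cofiber $n$ of $\Phi\ev m^C\to m^C$ vanishes on $W_D\setminus w_D$. Lemma~\ref{lem:translate} now gives
\[
\partial_wm\simeq\partial_{w_D}m^C\simeq\partial_{w_D}n\simeq n(D,w_D).
\]
By Proposition~\ref{prop:free}, the last object is the cofiber of $\mu\colon\Ind_{D'}^D\ev m^C\to m^C(D,w_D)$. This is the Mackey map of $m$ at $C$.
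\end{proof}

\begin{cor}\label{cor:key}
Let $m\in\cM_I$.
\begin{enumerate}
\item If $m$ is Mackey on a lower set $Z$, then it is free on $Z$.
\item If $m$ is Mackey at $C=[KdI]$ and on $\{v<\max C\}$, then $m^C$ is free on $W_K$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (1) is immediate. For (2), apply Proposition~\ref{prop:key} to $m^C$, using \eqref{eq:translate}.
\end{proof}

Part (1) is a recognition principle: any filtration with the Mackey property is the Bruhat filtration. Part (2) yields the relations among the twists.

\begin{prop}\label{prop:mult}
Suppose that all free objects are Mackey on a lower set $Z$. Let $u\colon K\to J$ be a ribbon and let $[KdI]=dW_I$. Assume that $\ell(ud)=\ell(u)+\ell(d)$, that $ud$ is minimal in $udW_I$, and that $udW_I\subset Z$. Then
\[
c\colon T_u\an{\delta_{KdI}}\to\an{\delta_{J,ud,I}}
\]
is an equivalence.
\end{prop}
\begin{proof}
We induct on $\ell(u)$, the case $u=e$ being clear. Choose $s\in L(u)$ and put $D=J\cup s$. The left descent set of $w_Ju=uw_K$ contains $D$. So $D$ is spherical and $w_Ju=w_Du_2$, with lengths adding. Thus $u=u_1u_2$ is a length-additive product of the elementary ribbon $u_1=w_Jw_D\colon J_1\to J$ and a ribbon $u_2\colon K\to J_1$.

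Put $y=u_2d$. It is minimal in $yW_I$, being a suffix of $ud$. It is minimal in $W_Dy$, because $w_Dy=w_Jud$ has length $\ell(w_D)+\ell(y)$. The set $D\cap yIy^{-1}$ contains $J_1$. It is not all of $D$, since $ud\notin yW_I$. So the coset $C=[DyI]$ has $D'=J_1$, and its maximal element is $u_1yw_I=udw_I\in Z$. By Corollary~\ref{cor:key}(2), each $(\Phi x)^C$ is free on $W_D$. Construction~\ref{const:lax} therefore shows that
\[
c\colon T_{u_1}\an{\delta_{J_1yI}}\to\an{\delta_{J,ud,I}}
\]
is an equivalence.

Since $uw_K\le udw_I$, the same argument applies with $[KeK]$ in place of $[KdI]$, and gives $T_{u_1}T_{u_2}\simeq T_u$. By induction $T_{u_2}\an{\delta_{KdI}}\simeq\an{\delta_{J_1yI}}$. The claim follows from the associativity of $c$.
\end{proof}

\begin{cor}\label{cor:relations}
All free objects are Mackey on a lower set $Z$ if and only if $\lambda_{JdI}$ is invertible for all $[JdI]\subset Z$. In a Mackey cube the following hold.
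\begin{enumerate}
\item If $u,d$ are composable ribbons whose lengths add, then $c\colon T_uT_d\to T_{ud}$ is invertible.
\item Twists commute with restriction and induction: $\Res T_d\simeq T_d\Res$ and $T_d\Ind\simeq\Ind T_d$.
\item The Bruhat filtration of $\Res^K_J\Ind^K_I$ has graded pieces $\Ind_{J'}^JT_d\Res^I_{I'}$.
\end{enumerate}
\end{cor}
\begin{proof}
We have $\lambda_{JdI}=\mu\circ\Ind(\lambda_{J'dI})$, where $\mu$ is the Mackey map at $[JdI]$. So invertibility of the maps $\lambda$ implies the Mackey property. Conversely, Proposition~\ref{prop:mult} applied to $\res=\delta_{I'eI}$ shows that $\lambda_{J'dI}$ is invertible.

Part (1) is a case of Proposition~\ref{prop:mult}, and (3) is clear. For (2), the objects $\res\circ\delta_d$ and $\delta_d\circ\ind$ are skyscrapers by Lemma~\ref{lem:rules}(1), and we apply $\lambda$ to them.
\end{proof}

\subsection{A finite criterion}
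\begin{prop}\label{prop:local}
Let $Z$ be a lower set. Suppose that, whenever $w_D\in Z$, all free objects are Mackey at the cosets with maximal element $w_D$. Then all free objects are Mackey on $Z$.
\end{prop}
\begin{proof}
Let $m\in\cM_I$ be free and let $w\in Z\cap\bD(I,\emptyset)$. By induction, $m$ is Mackey on $\{v<w\}$. If $w=w_I$, the Mackey maps at cosets with maximal element $w$ are identities. Otherwise put $D=L(w)$ and $C=W_DwW_I$. By Proposition~\ref{prop:key}, $m$ is Mackey at $C$. By Corollary~\ref{cor:key}(2), $m^C$ agrees with a free object on $W_D$. As $w_D\le w$, the hypothesis and \eqref{eq:translate} show that $m$ is Mackey at every coset with maximal element $w$.
\end{proof}

For $I\subset K$ we write $I^*=w_KIw_K$.

\begin{prop}\label{prop:maximal}
Suppose that $\lambda$ is invertible for all cosets in $W_D$, for every $D\subsetneq K$. Then it is invertible for all cosets in $Z=W_K\setminus w_K$.

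Suppose further that it is invertible for $W_Jw_KW_I$ whenever $I,J$ are maximal proper subsets of $K$ with $J\ne I^*$. Then it is invertible for all cosets in $W_K$.
\end{prop}
\begin{proof}
The first claim follows from Proposition~\ref{prop:local} and Corollary~\ref{cor:relations}. For the second, let $m\in\cM_I$ be free and let $I,J\subset K$. We must show that $m$ is Mackey at $W_Jw_KW_I$. This is trivial if $I=K$, and follows from Proposition~\ref{prop:free} if $J=K$. Assume that both are proper.

\emph{Step 1: $J$ is maximal.} If $I$ is maximal too, then either $J=I^*$ and the Mackey map is an identity, or the hypothesis applies. In the latter case $\lambda_{J'dI}$ is invertible because $dW_I\subset Z$. Indeed, $w_K\in dW_I$ would give $d=w_Kw_I$, with left descent set $K\setminus I^*$, and hence $J\subset I^*$.

If $I$ is not maximal, choose a maximal $\tilde I\supset I$ with $\tilde I^*\ne J$. Let $[Jd\tilde I]$ contain $w_K$ and put $J'=J\cap d\tilde Id^{-1}$. As we just saw, $dW_{\tilde I}\subset Z$. The object $\ind\,m\in\cM_{\tilde I}$ is free, and so it is Mackey at $[Jd\tilde I]$. This says that
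\[
\mu_a\colon\Ind_{J'}^Jm(a)\to m(\ind\circ a),\qquad a=\delta_{J'd\tilde I}\circ\ind=\one_{dW_{\tilde I}}\in\hD(I,J'),
\]
is an equivalence.

Filter $a$ by the skyscrapers $\delta_{J'zI}$. By the mirror of Lemma~\ref{lem:K}, the cosets $[JzI]$ are precisely the distinct $(J,I)$-cosets in $[Jd\tilde I]$, and $J\cap zIz^{-1}\subset J'$. The graded pieces of $\mu_a$ are the maps
\[
\Ind_{J'}^Jm(\delta_{J'zI})\to m(\delta_{JzI}).
\]
Since $[J'zI]\subset Z$, the object $m$ is Mackey at $[J'zI]$. So such a piece is invertible if and only if $m$ is Mackey at $[JzI]$. All of these cosets lie in $Z$, except the one containing $w_K$. As $\mu_a$ is invertible, so is the remaining piece.

\emph{Step 2: $J$ is arbitrary.} Choose a maximal $\tilde J\supset J$ and put $C=W_{\tilde J}w_KW_I$. By Step 1 and Corollary~\ref{cor:key}(2), $m^C$ is free on $W_{\tilde J}$. It is therefore Mackey on $W_{\tilde J}$, and we conclude by \eqref{eq:translate}.
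\end{proof}

\begin{thm}\label{thm:criterion}
A $W$-cube is a schober if and only if, for all $s,t\in K\in\cP$, the coset $[JdI]\ni w_K$ with $I=K\setminus s$ and $J=K\setminus t$ satisfies the following condition: $T_d$ is invertible if $J=I^*$, and $\lambda_{JdI}$ is invertible if $J\neq I^*$.
\end{thm}
\begin{proof}
The conditions are clearly necessary. If they hold, Proposition~\ref{prop:maximal} and induction on $K$ show that $\lambda$ is invertible for the cosets in each $W_K$. The cube is then Mackey by Proposition~\ref{prop:local} and Corollary~\ref{cor:relations}. The proof of Proposition~\ref{prop:mult} writes every ribbon as a length-additive product of elementary ones. So all twists are invertible by Corollary~\ref{cor:relations}(1).
\end{proof}

\subsection{Perverse sheaves and flag varieties}
Let $W$ be the Weyl group of a complex reductive group $G$. By \cite{KS22}, perverse sheaves on $W\backslash\mathfrak h$ that are smooth along the natural stratification are equivalent to \emph{mixed Bruhat sheaves}. Such an object assigns a vector space $E(C)$ to each double coset $C=[JdI]$. It is covariant under enlarging $I$, through maps $\partial'$, and contravariant under enlarging $J$, through maps $\partial''$. There are two further axioms.
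\begin{enumerate}
\item[(i)] The maps $\partial'$ and $\partial''$ are invertible whenever $|J'|$ does not change.
\item[(ii)] Let $C_1,C_2\subset C$ arise by shrinking the right and the left index, respectively. Then $\partial''\partial'\colon E(C_1)\to E(C_2)$ is the sum of the maps $\partial'\partial''$ through the cosets in $C_1\cap C_2$ with both indices shrunk.
\end{enumerate}

\begin{prop}\label{prop:perv}
For a $W$-schober $X$, the spaces $E[JdI]=K_0(X_{J'})\otimes\mathbb Q$ form a mixed Bruhat sheaf.
\end{prop}
\begin{proof}
Enlarging $I$ enlarges $J'$, and we let $\partial'$ be induction. For $[J,ud,I]\subset[KdI]$ as in Lemma~\ref{lem:K}, let $\partial''=T_u\Res^{K'}_{M}$, where $M=K'\cap u^{-1}Ju$. Functoriality follows from Corollary~\ref{cor:relations}(1),(2). Axiom (i) holds because twists are invertible.

For (ii), let $C=[Kd\tilde I]$, $C_1=[Kd_1I]$ and $C_2=[J,ud,\tilde I]$. Put $K'=K\cap d\tilde Id^{-1}$ and $K_1=K\cap d_1Id_1^{-1}$. By Corollary~\ref{cor:relations},
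\[
\partial''\partial'=T_u\Res^{K'}_M\Ind^{K'}_{K_1}=\sum_{[MvK_1]\subset W_{K'}}\Ind\,T_{uv}\Res .
\]
By Lemma~\ref{lem:K} and its mirror, the $(J,I)$-cosets in $C_1\cap C_2$ are the $[J,uvd_1,I]$ for the same elements $v$. The corresponding maps $\partial'\partial''$ are the summands above.
\end{proof}

\begin{prop}\label{prop:flags}
The categories $X_J=D^b_c(G/P_J)^\op$, with $\Res=\pi^*$ and $\Ind=\pi_*$ for the projections $\pi$, form a $W$-schober.
\end{prop}
\begin{proof}
Let $O_{JdI}\subset G/P_J\times G/P_I$ be the $G$-orbit indexed by $[JdI]$, with projections $p$ and $q$. For $x\in X_I$ and $w=\max[JdI]$, let $m(J,w)=p_*q^*x$, computed on the closure of this orbit. By proper base change this defines an object of $\cM_I$ with $\ev m=x$. Its graded piece $m(\delta_{JdI})$ is $p_!q^*x$, computed on the orbit itself. Since $P_J\cap dP_Id^{-1}\subset P_{J'}$, the projection $O_{J'dI}\to O_{JdI}$ is an isomorphism. So $m$ is Mackey, and hence free. Thus $X$ is a Mackey cube.

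On $G/B$ the twists $T_s$ are invertible \cite[\S4]{KS14}, and hence so are all twists. For a ribbon $d\colon I\to J$, the orbit $O_{\emptyset d\emptyset}$ is the pullback of $O_{JdI}$ along either of $G/B\to G/P_I$ and $G/B\to G/P_J$. By smooth base change, the conservative functors $\pi^*$ carry the adjunction $p_!q^*\dashv q_*p^!$ to the corresponding adjunction on $G/B$. Its unit and counit are therefore invertible.
\end{proof}

\section{The coherent braid group action}\label{sec:braid}

\begin{defn}
Let $\cR$ be the simplicial set whose $n$-simplices are the chains of ribbons
\[
I_0\xrightarrow{d_1}I_1\to\cdots\xrightarrow{d_n}I_n\qquad\text{with}\qquad\ell(d_n\cdots d_1)=\textstyle\sum_i\ell(d_i).
\]
Its fundamental groupoid $\Pi$ is the \emph{ribbon groupoid}. We write $[d]$ for the class of a ribbon, and note that $\ell$ extends to a functor $\Pi\to\mathbb Z$.
\end{defn}

\begin{thm}\label{thm:mon}
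Every Mackey cube $X$ determines a functor $\Mon(X)\colon\cR\to\St$, naturally in $X$. It sends $I$ to $X_I$, a ribbon $d$ to $T_d$, and a $2$-simplex to the equivalence $c\colon T_uT_d\to T_{ud}$.
\end{thm}
\begin{proof}
We first let $\cR$ act on the categories $\cM_I$, and then transfer the action to the free objects.

Consider the Segal space of $1$-morphisms of $\hD$. Its space of $n$-simplices is
\[
\coprod_{I_0,\dots,I_n}\ \prod_{i=1}^n\hD(I_{i-1},I_i)^\simeq .
\]
A simplex $(d_1,\dots,d_n)$ of $\cR$ determines the component of $(\delta_{d_1},\dots,\delta_{d_n})$. These components are distinct, and they are contractible because skyscrapers have contractible automorphism spaces. By Lemma~\ref{lem:rules}(3) and the identity $\delta_{IeI}=\id_I$, they form a simplicial subspace equivalent to $\cR$. We obtain a functor $\cR\to\hD$. Its composite with $\cM\colon\hD\to\St$ classifies a cartesian fibration $\widetilde\cM\to\cR^\op$. An edge over $d\colon I\to J$, from $n\in\cM_J$ to $m\in\cM_I$, is a morphism $n\to\delta_dm$.

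Let $\mathcal T\subset\widetilde\cM$ be the full simplicial subset on the free objects. Then $\mathcal T\to\cR^\op$ is an inner fibration, and $\ev$ identifies its fibres with the $X_I$. For free $n$ we have
\[
\hom(n,\delta_d\Phi x)\simeq\hom(\ev n,T_dx).
\]
Hence $\mathcal T\to\cR^\op$ is locally cartesian, with transport functors $T_d$. An edge $n\to\delta_dm$ of $\mathcal T$ is locally cartesian exactly when $\ev$ inverts it.

Over a $2$-simplex $(d,u)$, a composite of locally cartesian edges has the form
\[
\Phi T_uT_dx\to\delta_u\Phi T_dx\to\delta_u\delta_d\Phi x\simeq\delta_{ud}\Phi x .
\]
Applying $\ev$ gives $c\colon T_uT_dx\to T_{ud}x$, which is invertible by Corollary~\ref{cor:relations}(1). A locally cartesian fibration in which locally cartesian edges compose is cartesian \cite[2.4.2.8]{HTT}. We define $\Mon(X)$ to be the functor classifying $\mathcal T$. A morphism of cubes preserves free objects and commutes with $\ev$. It therefore induces a map of these fibrations that preserves cartesian edges, and this gives naturality.
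\end{proof}

Let $\cR_\emptyset\subset\cR$ be the component of $\emptyset$. Its simplices are all length-additive tuples in $W$. Let $\Br_W^+$ be the positive braid monoid. The natural map $\cR_\emptyset\to B\Br_W^+$ is a weak homotopy equivalence, by \cite{De} for finite $W$ and by \cite[Thm.~5.1]{Do} in general; see also \cite{TT21}. Moreover, $B\Br^+_W$ is equivalent to the orbit space of the complexified hyperplane complement \cite{Do}. For finite $W$ it is a $K(\Br_W,1)$.

\begin{cor}\label{cor:action}
For a $W$-schober $X$, the functor $\Mon(X)$ is a local system on the realization $|\cR|$. It restricts to a local system with fibre $X_\emptyset$ on the orbit space of the hyperplane complement. For finite $W$, this is a map of $\mathbb E_1$-groups $\Br_W\to\operatorname{Aut}(X_\emptyset)$ that sends the standard generators to the $T_s$.
\end{cor}
\begin{proof}
The functor $\Mon(X)$ sends every edge to an equivalence, so it factors through $|\cR|$.
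\end{proof}

\section{Schobers of type $A$}\label{sec:A}
Throughout this section, $W$ is a symmetric group. We identify a composition with the set of simple transpositions that preserve its blocks. Passing to opposite categories turns the diagrams of \cite{DW}, whose functors have right adjoints, into $W$-cubes. We begin by rewriting \cite[Def.~3.17]{DW} in our notation; see also \cite[\S2]{vdK}.

Fix $s,t\in K$ and put $I=K\setminus s$ and $J=K\setminus t$. For $E\subset K$ let
\[
U(E)=\Ind_{J\cap E}^J\Res^E_{J\cap E}\Ind^E_{I\cap E}\Res^I_{I\cap E}\colon X_I\to X_J .
\]
The Beck--Chevalley maps make this covariant in $E$. To describe this coherently, let $\Gamma_I(X)$ be the category of all sections, along $E\mapsto I\cap E$, of the fibration classified by $X$. Its objects are coherent families of maps $x_E\to\Res x_{E'}$ for $E\subset E'$. Restriction $\Gamma_K(X)\to\Gamma_I(X)$ has a left adjoint, which is computed pointwise \cite[7.3.2.6]{HA}. The diagram $U$ is the composite
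\begin{equation}\label{eq:U}
X_I\xrightarrow{\Res}\Gamma_I(X)\xrightarrow{\Ind}\Gamma_K(X)\xrightarrow{\Res}\Gamma_J(X)\xrightarrow{\Ind}\Fun(2^K,X_J).
\end{equation}

Suppose that $s$ and $t$ lie in the same component of $K$. Number this component $s_1,\dots,s_{n-1}$, write $\{s,t\}=\{s_p,s_q\}$ with $p\le q$, and put $r=\min(p,n-q)$. For $0\le k\le r$ let
\[
F_k=\{s_{p-k},s_{q+k}\},
\]
omitting the undefined symbols $s_0$ and $s_n$. The set $A=\{k:F_k\neq\emptyset\}$ is $\{0,\dots,r-1\}$ if $p+q=n$, and $\{0,\dots,r\}$ otherwise. For $\epsilon\subset A$ put $E_\epsilon=K\setminus\bigcup_{k\in\epsilon}F_k$. The Beck--Chevalley cube of the bifactorization cube of \cite{DW} is $\epsilon\mapsto U(E_\epsilon)$. Let $Q$ be its total cofiber.

The cube $X$ is a schober in the sense of \cite{DW} if the following hold for all $s,t\in K$.
\begin{enumerate}
\item[(DW1)] If $s,t$ lie in different components, the map $U(I\cap J)\to U(K)$ is invertible.
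\item[(DW2)] If they lie in the same component, then $Q$ is an equivalence when $p+q=n$, and $Q\simeq0$ otherwise.
\end{enumerate}
Condition (DW1) is far-commutativity, imposed for both orientations of a square as in \cite[\S2.2]{DW}; larger squares are pastings of these. For $K=S$, condition (DW2) is twist invertibility and defect vanishing, and recursiveness extends it to all $K$. For three strands these are conditions (A2.2)--(A2.6) of \cite[\S2.3]{DW}.

\begin{lem}\label{lem:Q}
Suppose that $\lambda$ is invertible for all cosets in $W_K\setminus w_K$. Let $s,t$ lie in the same component of $K$, and let $[JdI]$ contain $w_K$. Then $Q\simeq T_d$ if $p+q=n$, and $Q\simeq\cof(\lambda_{JdI})$ otherwise.
\end{lem}
\begin{proof}
The $(J,I)$-cosets in $W_K$ form a chain $[Jd_0I]<\dots<[Jd_rI]$. Here $d_k$ exchanges two adjacent blocks, of sizes $k$ and $q-p+k$, which fill the positions $p-k+1,\dots,q+k$. Let $E=E_\epsilon$. Then $d_k\in W_E$ if and only if no element of $\epsilon$ is smaller than $k$. In that case
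\[
W_E\cap[Jd_kI]=[J\cap E,\,d_k,\,I\cap E],
\]
and the ribbon attached to this coset is
\begin{equation}\label{eq:core}
d_k\colon (I\cap E)\setminus F_k\to(J\cap E)\setminus F_k .
\end{equation}
In the other case the intersection is empty. Let $w(E,k)$ be the maximal element of $W_E\cap\bigcup_{j\le k}[Jd_jI]$. It increases with $E$ and with $k$, and $w(E,r)=w_E$.

We use these elements to filter the cube $U$. Restrict all sections to the poset of the $E_\epsilon$. The functor $\ev\colon\Gamma_I(\cM)\to\Gamma_I(X)$ has the pointwise left adjoint $\Phi$. By Proposition~\ref{prop:free}, the middle composite in \eqref{eq:U} is $\ev\circ\res\circ\ind\circ\Phi$.

Any increasing family $v_E\in\bD(I\cap E,J\cap E)$ satisfies $v_E\circ\res\le\res\circ v_{E'}$ for $E\subset E'$. As $\bD$ is locally a poset, such a family is a lax natural transformation. It therefore induces a functor $\Gamma_I(\cM)\to\Gamma_J(\cM)$, functorially in the family. The composite $\res\circ\ind$ is the family $w_E$. So the families $w(E,k)$ give a sequence of cubes
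\[
0=U_{-1}\to U_0\to\dots\to U_r=U,\qquad U_k(E)=\Ind\,\an{h_{w(E,k)}}\,\Res .
\]

Let $G_k=\cof(U_{k-1}\to U_k)$. Then $G_k(E)=\Ind\an{\delta_{J\cap E,d_k,I\cap E}}\Res$ if $d_k\in W_E$, and $G_k(E)\simeq0$ otherwise. An edge between two vertices of the first kind is induced by the map $\Phi\Res\to\res\,\Phi$ and by the equivalence
\[
\ind\circ\delta_{J\cap E,d_k,I\cap E}\circ\res\simeq\delta_{J\cap E',d_k,I\cap E'} .
\]
In other words, it is a comparison map of Construction~\ref{const:lax}.

Let $k<r$. Adding $k$ to $\epsilon$ changes neither the condition $d_k\in W_E$ nor the ribbon \eqref{eq:core}. The cosets involved avoid $w_K$, so their maps $\lambda$ are invertible. By associativity of $c$, every edge of $G_k$ in direction $k$ is an equivalence. The total cofiber of $G_k$ therefore vanishes.

Thus $Q$ is the total cofiber of $G_r$, which is supported on the subsets $\epsilon\subset\{r\}$. If $p+q=n$, only the terminal vertex $T_{d_r}$ remains. Otherwise a single terminal edge remains, and by \eqref{eq:core} it is $\lambda_{Jd_rI}$.
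\end{proof}

\begin{thm}\label{thm:DW}
For a symmetric group $W$, a cube satisfies \textup{(DW1)} and \textup{(DW2)} if and only if it is a $W$-schober. Consequently, Theorem~\ref{C} holds.
\end{thm}
\begin{proof}
We compare with the conditions of Theorem~\ref{thm:criterion} by induction on $K$. Suppose that they hold for all proper subsets of $K$. By Proposition~\ref{prop:maximal}, $\lambda$ is then invertible for the cosets in $W_K\setminus w_K$.

If $s,t$ lie in different components, then $W_K=[JeI]$, and $\lambda_{JeI}$ is the Beck--Chevalley map of (DW1). If they lie in the same component, then $J=I^*$ exactly when $p+q=n$, and Lemma~\ref{lem:Q} identifies the two conditions. This proves the equivalence and shows that the higher twists of \cite{DW} are our elementary twists. The coherent braid group action is now Corollary~\ref{cor:action}, read in opposite categories.

Finally, a ribbon out of a composition with $k$ blocks is a permutation of the blocks. Lengths of ribbons add exactly when the lengths of these permutations add in $S_k$. So each component of $\cR$ is the covering of the space $\cR_\emptyset$ for $S_k$ that records the sizes of the blocks. It is therefore equivalent to the space of configurations of $k$ points in $\mathbb C$ with those multiplicities, which is the corresponding stratum of the symmetric product.
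\end{proof}

\section{The walking Coxeter schober}\label{sec:walking}
Let $\bA$ be a locally stable $2$-category. A \emph{cube in $\bA$} is a functor $X\colon\cP^\op\to\bA$ whose transition maps have left adjoints. For each object $Y$ we obtain a cube $\bA(Y,X)$ of stable categories, and maps in $Y$ induce morphisms of cubes. By the naturality in Construction~\ref{const:lax}, the functor $\an a$ for $\bA(Y,X)$ is composition with the $1$-morphism $\an a(\id_{X_I})\colon X_I\to X_J$. Likewise, each $\lambda_{JdI}$ is induced by a $2$-morphism of $\bA$. We call $X$ a \emph{$W$-schober in $\bA$} if these twists and $2$-morphisms are invertible.

Applying Theorem~\ref{thm:mon} to the cubes $\bA(Y,X)$, passing to maximal subgroupoids and using the Yoneda lemma, we obtain the monodromy $\cR\to\bA$ of a schober. A locally exact functor $F\colon\bA\to\mathbb B$ induces morphisms of cubes $\bA(Y,X)\to\mathbb B(FY,FX)$. It therefore preserves twists, the maps $\lambda$, schobers and monodromy. For $\bA=\St$ we recover the earlier notions, because our constructions commute with taking exact functors out of $Y$.

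\begin{const}
Starting from $\cP^\op$, freely adjoin a left adjoint to every morphism, and stabilize the mapping categories as in \cite{AG}. The result is the free locally stable $2$-category on a cube. Now invert its $1$-morphisms $T_d$ and its $2$-morphisms $\lambda_{JdI}$, by forming pushouts of locally stable $2$-categories. We call the result the \emph{walking $W$-schober} $\Sch_W$. By construction, the space of locally exact functors $\Sch_W\to\bA$ is the space of $W$-schobers in $\bA$.
\end{const}

To study $\Sch_W$ we need enough examples, and we build them from nil-Coxeter monoids.

\begin{const}
Fix $I_0\in\cP$. For $K\in\cP$ define an ordinary category $\cN_K$, enriched in pointed sets, as follows.
\begin{itemize}
\item Its objects are the pairs $(I_1,\beta)$ with $I_1\subset K$ and $\beta\in\Pi(I_0,I_1)$.
\item Its nonzero morphisms $(I_1,\beta)\to(I_2,\gamma)$ are the ribbons $f\colon I_1\to I_2$ in $W_K$ with $\gamma=[f]\beta$.
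\item The composite of two ribbons is their product if lengths add, and zero otherwise.
\end{itemize}
Let $N_K$ be the category of left modules over the spectral category $\Sigma^\infty\cN_K$, and let $P_x\in N_K$ be the module corepresented by $x$. Restriction along $\cN_J\subset\cN_K$ makes $N$ a cube of presentable categories, with $\Ind P_x\simeq P_x$.
\end{const}

\begin{prop}\label{prop:nil}
The cube $N$ is a $W$-schober. For a ribbon $d\colon I\to J$ and $I_1\subset I$, we have $T_dP_{(I_1,\beta)}\simeq P_{(dI_1d^{-1},[d]\beta)}$.
\end{prop}
\begin{proof}
Fix $x=(I_1,\beta)\in\cN_I$. For a finite union $Y$ of $(J,I)$-cosets, let $B_Y$ be the sum of copies of the sphere spectrum indexed by the ribbons $f\in Y$ from $I_1$ to subsets of $J$. We place $f$ at the object $(fI_1f^{-1},[f]\beta)$, and let $\cN_J$ act by length-additive multiplication.

Such a ribbon factors uniquely as $f=uf_0$, with $u\in W_J$ and $f_0$ minimal in $W_Jf=W_JfW_{I_1}$. Since $f_0W_{I_1}f_0^{-1}\subset W_J$, Lemma~\ref{lem:K}(1) shows that $f_0$ is a ribbon to a subset of $J$. It follows that $u$ is a ribbon too. Hence $B_Y$ is a sum of corepresentable modules, one for each of its ribbons $f_0$ that is minimal in $W_Jf_0$.

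The formula $m(J,w)=B_{\{v\le w\}}$ defines an object of $\cM_I$, naturally in $x$, with $\ev m=P_x$. We have $m(\delta_{JdI})\simeq B_{[JdI]}$, because each $f$ contributes to $m(J,w)$ exactly for the $w$ above the coset of $f$. By the mirror of Lemma~\ref{lem:K}, the generators of $B_{[JdI]}$ lie in $dW_I$, have target in $J'$, and are exactly the generators of the $\cN_{J'}$-module $B_{[J'dI]}$. So $m$ is Mackey, and $m\simeq\Phi P_x$ by Corollary~\ref{cor:key}(1). The functors $\an a$ preserve colimits and the $P_x$ generate, so $N$ is a Mackey cube.

For a ribbon $d\colon I\to J$, the module $T_dP_x=B_{dW_I}$ has the single generator $d$. This identification is natural in $x$. It shows that $T_d$ is the equivalence induced by the isomorphism $\cN_I\cong\cN_J$ given by conjugation with $d$.
\end{proof}

\begin{thm}\label{thm:walking}
The group $K_0(\Sch_W(I,J))$ is free on the classes of the $1$-morphisms $\Ind_{J_1}^JT_\beta\Res^I_{I_1}$, where $I_1\subset I$, $J_1\subset J$ and $\beta\in\Pi(I_1,J_1)$. Here $T_\beta$ is the monodromy along $\beta$.
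\end{thm}
\begin{proof}
Consider the locally full sub-$2$-category of $\Sch_W$ whose mapping categories are generated, as stable categories, by composites of $\Ind$, $\Res$ and the $T_d^{\pm1}$. The universal cube is a schober in it. Its inclusion therefore has a section, and these composites generate all mapping categories. By Corollary~\ref{cor:relations}(2),(3), the span of the stated classes is closed under composition. Hence these classes span.

Suppose that they satisfy a nontrivial linear relation. Among the terms that occur, consider those with $|I_1|$ maximal. Among these, choose a term $(I_0,\beta_0,J_0)$ with $\ell(\beta_0)$ minimal. Form the schober $N$ for this $I_0$. By the proof of Proposition~\ref{prop:nil}, the stable subcategories generated by the $P_x$ form a schober as well. In their Grothendieck groups the classes $[P_x]$ are linearly independent. Indeed, the matrix of Euler characteristics $\chi(P_x(y))$ is unitriangular with respect to length.

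Evaluate the relation on $P_{(I_0,1)}\in N_I$. Terms with $|I_1|<|I_0|$ give zero, since then $N_{I_1}=0$. A term $(I_1,\beta,J_1)$ with $|I_1|=|I_0|$ gives
\[
\sum_f\,[P_{(J_1,\beta[f])}],
\]
summed over the ribbons $f\colon I_0\to I_1$ in $W_I$. By minimality of $\ell(\beta_0)$, the equation $\beta[f]=\beta_0$ forces $f=e$. So only the chosen term contributes to $[P_{(J_0,\beta_0)}]$. Its coefficient must vanish, which is a contradiction.
\end{proof}

The same examples give the converse in Theorem~\ref{B}.

\begin{thm}\label{thm:realize}
Let $W$ be finite. Every coherent action of $\Br_W$ on a presentable stable category is equivalent to the monodromy action on $X_\emptyset$ for some $W$-schober $X$.
\end{thm}
\begin{proof}
Let $\cU$ be the category of $\Br_W$-graded spectra with the convolution product. Coherent actions of $\Br_W$ on presentable stable categories are the same as $\cU$-modules. Take $I_0=\emptyset$. Then $\Br_W$ acts on the diagram $K\mapsto\cN_K$ by right multiplication. So $N$ is a cube in the $2$-category of right $\cU$-modules, with $N_\emptyset=\cU$. It is a schober there, since invertibility is detected on underlying categories.

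Its monodromy is a monoidal functor $\Br_W\to\operatorname{End}_\cU(\cU)\simeq\cU$, which extends to a colimit-preserving monoidal functor $\theta\colon\cU\to\cU$. By Proposition~\ref{prop:nil}, $\theta$ sends each generator $P_\beta$ to an object equivalent to $P_\beta$. Thus $\theta$ is an equivalence.

For a left $\cU$-module $\mathcal C$, the functor $-\otimes_\cU\mathcal C$ is locally exact. Hence $N\otimes_\cU\mathcal C$ is a schober with monodromy $\theta^*\mathcal C$. Since $\theta$ is an equivalence, every left $\cU$-module is of this form.
\end{proof}

\end{document}
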